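\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\mc}{\mathcal}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}
\title[Graph packing and independent transversals]{Asymptotically optimal bounds for graph packing, independent transversal decompositions, and list packing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two $n$-vertex graphs with maximum degrees $\Delta_1\le\Delta_2$ pack whenever $\Delta_1\Delta_2\le(1-o(1))n$, where the $o(1)$ term tends to zero as $\Delta_1\to\infty$. This is the asymptotic form of the Bollob\'as--Eldridge--Catlin conjecture. We also prove a conjecture of Loh and Sudakov on decomposing locally sparse graphs into independent transversals, and deduce that graphs of maximum degree $\Delta$ have list packing number at most $(1+o(1))\Delta$. All three results follow from one theorem about perfect matchings which avoid prescribed pairs of edges.
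\end{abstract}
\maketitle

\section{Introduction}
Two graphs $G_1,G_2$ on $n$ vertices \emph{pack} if some bijection $V(G_1)\to V(G_2)$ sends no edge of $G_1$ to an edge of $G_2$. Equivalently, $G_1$ is isomorphic to a spanning subgraph of the complement of $G_2$. Write $\Delta_1\le\Delta_2$ for the two maximum degrees. In the 1970s, Bollob\'as and Eldridge \cite{BE} and Catlin \cite{Cat} conjectured that $G_1$ and $G_2$ pack whenever
\[
(\Delta_1+1)(\Delta_2+1)\le n+1 .
\]
When one of the graphs is a disjoint union of equal cliques, this is the Hajnal--Szemer\'edi theorem \cite{HS}. The conjecture is known for $\Delta_1\le2$ \cite{AB,AF}, for $\Delta_1=3$ and large $n$ \cite{CSS}, and under structural assumptions such as small degeneracy \cite{BKN}. For a bipartite $G_1$, recent work of Allen, B\"ottcher, Skokan and Sudakov \cite{ABSS} goes beyond the conjectured bound in a range of degrees.

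For arbitrary graphs, even the leading constant has been open. Sauer and Spencer \cite{SS} showed that $\Delta_1\Delta_2<n/2$ suffices, and the best general bound known to us is the following.

\begin{thm}[Kaul, Kostochka and Yu \cite{KKY}]
If $\Delta_1,\Delta_2\ge300$ and $(\Delta_1+1)(\Delta_2+1)\le0.6n+1$, then $G_1$ and $G_2$ pack.
\end{thm}

There is a similar gap in two colouring problems. Suppose that the vertices of a graph $G$ of maximum degree $\Delta$ are divided into parts of size $n$. An \emph{independent transversal} is an independent set with exactly one vertex in each part. Loh and Sudakov \cite{LS} proved that one exists if $\Delta\le(1-\epsilon)n$ and each vertex has $o(n)$ neighbours in each part. They conjectured that under the same hypotheses $V(G)$ can be partitioned into independent transversals. Chakraborti and Tran \cite{CT} found $(1-\epsilon)n$ disjoint ones.

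The second problem concerns the \emph{list packing number} of a graph, introduced by Cambie, Cames van Batenburg, Davies and Kang \cite{CCDK1}. This is the least $k$ such that, for every assignment of lists of size $k$ to the vertices, there are $k$ proper colourings from the lists, no two of which agree at any vertex. In \cite{CCDK2} they ask whether it is always at most $\Delta+1$, and prove the bound $2\Delta-2$ for $\Delta\ge4$.

We obtain the optimal leading constant in all three problems.

\begin{thm}\label{thm:applications}
The following statements hold for some absolute constant $C$.
\begin{enumerate}
\item Two $n$-vertex graphs with maximum degrees $1\le\Delta_1\le\Delta_2$ pack if
\[
\Delta_1\Delta_2\le\bigl(1-C\Delta_1^{-1/600}\bigr)n .
\]
\item Let $V(G)$ be divided into parts of size $n$, so that each vertex has at most $s$ neighbours in each part, where $s\geq1$. If $\Delta(G)\le(1-C(s/n)^{1/600})n$, then $V(G)$ can be partitioned into $n$ independent transversals.
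\item Every graph of maximum degree $\Delta\ge1$ has list packing number at most $\Delta+C\Delta^{599/600}$.
\end{enumerate}
\end{thm}

Part (2) settles the conjecture of Loh and Sudakov, with no restriction on the number of parts. Parts (1) and (3) are asymptotically sharp. Indeed, a union of $\Delta_2$ disjoint copies of $K_{\Delta_1+1}$ does not pack with a graph containing $K_{\Delta_2+1}$, and $K_{\Delta+1}$ has list packing number at least $\Delta+1$. We do not prove the exact bounds proposed in \cite{BE,Cat} and \cite{CCDK2}, and part (1) says nothing when $\Delta_1$ is small. The exponent $1/600$ has not been optimized.

Theorem~\ref{thm:applications} is a consequence of a more general statement. Let $K$ be a disjoint union of complete bipartite graphs. We call its components \emph{blocks}, its vertices \emph{lines} (\emph{rows} on one side and \emph{columns} on the other), and its edges \emph{cells}. A \emph{conflict graph} is a graph $\Gamma$ whose vertices are the cells, and a set of cells is \emph{conflict-free} if it is independent in $\Gamma$.

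\begin{thm}\label{thm:main}
There is an absolute constant $c>0$ with the following property. Let $\epsilon\in(0,1)$, and let $K$ be a disjoint union of finitely many copies of $K_{n,n}$. Suppose that each cell conflicts with at most $(1-\epsilon)n$ cells in total, and with at most $c\epsilon^{600}n$ cells on any one line. Then $K$ has a conflict-free perfect matching.
\end{thm}

\begin{proof}[Deduction of Theorem~\ref{thm:applications}]
For (1), take one block, with rows $V(G_1)$ and columns $V(G_2)$. Let $xu$ conflict with $yv$ when $xy\in E(G_1)$ and $uv\in E(G_2)$. A cell has at most $\Delta_1\Delta_2$ conflicts, of which at most $\Delta_2\le n/\Delta_1$ lie on any line. Apply Theorem~\ref{thm:main} with $\epsilon=(c\Delta_1)^{-1/600}$.

For (2), take one block for each part, with the vertices of the part as rows and a copy of $[n]$ as columns. The cell $(x,j)$ stands for putting $x$ in the $j$th transversal, and it conflicts with $(y,j)$ whenever $xy\in E(G)$. Apply Theorem~\ref{thm:main} with $\epsilon=(s/cn)^{1/600}$.

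For (3), form a graph on the pairs $(v,a)$ with $a$ in the list of $v$, joining $(v,a)$ to $(w,a)$ when $vw$ is an edge. Its parts correspond to the vertices $v$, and its independent transversals to the proper colourings from the lists. Now (2) applies with $s=1$, and gives (3) after enlarging $C$.
\end{proof}

\subsection{Techniques}
Our starting point is the work of Jain and Pham \cite{JP} on the threshold for Latin squares. They refine a random decomposition recursively, with errors that are summable over the scales, and condition at each scale on the conclusion of the Lov\'asz Local Lemma (LLL). Their key observation is that this conditioning, although it is on a very unlikely event, barely increases the probability of any event involving few variables. The conditioned measure is therefore still \emph{spread}, and spread can be used to control events which have too many dependencies for the LLL itself. We use both the recursion and this observation.

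\paragraph{\bf Where the constant $1$ comes from}
We match the blocks in $T$ rounds, arranged so that each cell has about $\Delta/T$ conflicts in each round, where $\Delta=\Delta(\Gamma)$. Call a cell available if it conflicts with no cell chosen so far. Suppose that the available cells have density at least $p$ on every line and in every large rectangle. The current blocks then have random perfect matchings which use each cell with probability at most about $1/(pn)$. An available cell of a later block is lost with probability at most about $\Delta/(Tpn)$, so the density falls from $p$ to about $p-\Delta/(Tn)$. It stays positive throughout if $\Delta\le(1-\epsilon)n$. Only upper bounds on the losses are needed.

\paragraph{\bf Recursive halving}
This plan requires many blocks, each with little influence on any other, whereas the packing problem has just one. We repeatedly replace each block by two blocks of half the order, which also halves the number of conflicts of a cell. At the end, the order $n$ of the blocks depends only on $\epsilon$, and a cell has at most $n^{1/10}$ conflicts in any block (Proposition~\ref{prop:reduction}).

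\paragraph{\bf Spread inside the Local Lemma}
Within a round, we cut each block into small tiles and match the tiles independently. There are two kinds of bad events: two chosen cells may conflict, or a later block may lose too many cells. An event of the second kind is very unlikely, but it may meet so many events of the first kind that the usual LLL condition fails. However, it remains unlikely under \emph{every} spread measure. Lemma~\ref{lem:spreadLLL} shows that this is enough, by placing the comparison used in \cite{JP} inside the inductive proof of the LLL.

\subsection{Related work}
The use of the LLL to find permutations avoiding given pairs goes back to Erd\H{o}s and Spencer \cite{ES}. Such arguments handle general conflict graphs of maximum degree $\mu n$ for a small constant $\mu$; see also \cite{CP}. For rainbow matchings in a properly coloured $K_{n,n}$, the constant $1$ was reached by Montgomery, Pokrovskiy and Sudakov \cite{MPS}. For independent transversals it was reached in \cite{RS,LS}. Repeated random halving was used for strong colourings by Alon \cite{Alon}, and to reduce local degrees in \cite{LS}. Embedding a graph by successive random perfect matchings is the method of R\"odl and Ruci\'nski \cite{RR}. The comparison bound for the LLL distribution is due to Haeupler, Saha and Srinivasan \cite{HSS}, and Harris and Srinivasan \cite{HarS} treat tail events with many dependencies in a related way, by partial resampling.

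\section{Preliminaries}
Logarithms are natural, and ``large'' means larger than an absolute constant. We need the following consequence of the max-flow min-cut theorem and K\H{o}nig's edge-colouring theorem (see \cite{LP}).

\begin{lem}\label{lem:flow}
A bipartite graph with parts $U,W$ of size $k$ contains $r$ edge-disjoint perfect matchings if $e(X,Y)\ge r(|X|+|Y|-k)$ for all $X\subseteq U$ and $Y\subseteq W$.
\end{lem}

Besides the symmetric LLL \cite{AS}, we use the following variant. Let $(\xi_v)_{v\in I}$ be finitely many independent random variables with finite ranges and joint law ${\bf P}$, and let $\eta\in(0,1]$. Call a probability measure $\nu$ on the same space \emph{$\eta$-spread} if
\[
\nu(\mc A)\le(1+\eta)^{|S|}\,{\bf P}(\mc A)
\]
for every $S\subseteq I$ and every event $\mc A$ determined by $(\xi_v)_{v\in S}$.

\begin{lem}\label{lem:spreadLLL}
Consider finitely many events $\mc E_j$, where $\mc E_j$ is determined by the variables in $S_j\subseteq I$. Suppose that $\nu(\mc E_j)\le x_j<1$ for every $\eta$-spread $\nu$, and that $\sum_{j:\,v\in S_j}x_j\le\eta/2$ for every $v\in I$. Then with positive ${\bf P}$-probability no $\mc E_j$ occurs.
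\end{lem}

\begin{proof}
For a set $J$ of indices, let $\mc G_J=\bigcap_{j\in J}\mc E_j^c$. We show by induction on $|J|$ that ${\bf P}(\mc G_J)>0$ and that ${\bf P}_J:={\bf P}(\cdot\mid\mc G_J)$ is $\eta$-spread. This is clear for $J=\emptyset$. Otherwise, the induction hypothesis gives ${\bf P}_{J'}(\mc E_j)\le x_j<1$ for all $J'\subsetneq J$ and all $j$, and in particular ${\bf P}(\mc G_J)>0$.

Let $\mc A$ be determined by the variables in $S$, and put $J_0=\{j\in J:S_j\cap S=\emptyset\}$. Adding the elements of $J\setminus J_0$ to $J_0$ one at a time, we get
\[
{\bf P}_{J_0}(\mc G_J)\ge\prod_{j\in J\setminus J_0}(1-x_j)\ge\prod_{v\in S}\Bigl(1-\sum_{j:\,v\in S_j}x_j\Bigr)\ge(1+\eta)^{-|S|}.
\]
As $\mc A$ is independent of $\mc G_{J_0}$, it follows that
${\bf P}_J(\mc A)\le{\bf P}_{J_0}(\mc A)/{\bf P}_{J_0}(\mc G_J)\le(1+\eta)^{|S|}{\bf P}(\mc A)$.
\end{proof}

Our upper tail estimates will be expressed through exponential moments. A random variable $Z\ge0$ is \emph{$(\mu,L)$-Poissonian} if
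\[
\EE e^{\theta Z}\le\exp\bigl(\mu(e^{\theta L}-1)/L\bigr)\qquad\text{for all }\theta\ge0 .
\]
This property is preserved when $\mu$ or $L$ is increased. For sums of independent variables with the same $L$, the parameters $\mu$ add.

\begin{lem}\label{lem:poisson}
Let $\eta\in(0,1]$.
\begin{enumerate}[(a)]
\item If $Z$ is $(\mu,L)$-Poissonian, then $\PP[Z>(1+\eta)\mu]\le\exp(-\eta^2\mu/(3L))$.
\item If $Z$ is $(\mu,L)$-Poissonian, then conditionally on an event of probability at least $q$ it is $(\mu/q,L)$-Poissonian.
\item Let $Z=\sum_vZ_v$, where $Z_v\in[0,L]$ is a function of $\xi_v$, and suppose that $Z$ has mean at most $\mu$ under ${\bf P}$. Then $Z$ is $(\mu,L)$-Poissonian under ${\bf P}$, and $((1+\eta)\mu,L)$-Poissonian under every $\eta$-spread measure.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is Markov's inequality with $\theta=\log(1+\eta)/L$. For (b), put $y=\mu(e^{\theta L}-1)/L$. The conditional mean of the nonnegative variable $e^{\theta Z}-1$ is at most $(e^y-1)/q\le e^{y/q}-1$.

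For (c), let $h_v=e^{\theta Z_v}-1$, so that $0\le h_v\le Z_v(e^{\theta L}-1)/L$. If $\nu$ is $\eta$-spread, then
\[
\EE_\nu e^{\theta Z}=\sum_{S\subseteq I}\EE_\nu\prod_{v\in S}h_v\le\prod_{v\in I}\bigl(1+(1+\eta)\EE_{\bf P}h_v\bigr)\le\exp\bigl((1+\eta)\mu(e^{\theta L}-1)/L\bigr).
\]
For $\nu={\bf P}$ the factor $1+\eta$ is not needed.
\end{proof}

We end with two facts about sampling without replacement. We will also use Hoeffding's inequality \cite{Hoe}: the average of a random $k$-subset of a list of numbers in $[0,1]$ deviates from the overall average by more than $\delta$, in a given direction, with probability at most $e^{-2\delta^2k}$.

\begin{lem}\label{lem:subgaussian}
From each of several disjoint finite sets, choose independently a uniformly random subset of a prescribed size, and let $R$ be the union of these subsets. For real weights $(w_x)$ and $t>0$, the sum $Y=\sum_{x\in R}w_x$ satisfies $\PP[|Y-\EE Y|>t\|w\|_2]\le2e^{-t^2}$.
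\end{lem}

\begin{proof}
The indicators of the events $x\in R$ are negatively associated \cite{JDP}. If all weights have the same sign, Hoeffding's lemma therefore gives $\EE e^{\theta(Y-\EE Y)}\le e^{\theta^2\|w\|_2^2/8}$ for all real $\theta$. In general, separating the positive and negative weights and using Cauchy--Schwarz gives the bound $e^{\theta^2\|w\|_2^2/4}$. Apply Markov's inequality with $\theta=\pm2t/\|w\|_2$.
\end{proof}

For an $a\times b$ matrix $H$, let $H(X,Y)$ be the sum of the entries in rows $X$ and columns $Y$, and put $\|H\|_+=\max_{X,Y}H(X,Y)/(ab)$. The next lemma is a version of the sampling lemma of Alon, Fernandez de la Vega, Kannan and Karpinski \cite{AFKK}.

\begin{lem}\label{lem:sampling}
Let $n$ be large and $\delta=n^{-1/25}$. Let $H$ have entries in $[-1,1]$ and at most $2n$ rows, and let $H'$ be the submatrix on a uniformly random set $R$ of $k\ge n^{1/5}$ rows. Then $\|H'\|_+\le\|H\|_++2\delta$ with probability at least $1-e^{-n^{1/10}}$.
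\end{lem}

\begin{proof}
Let $b$ be the number of columns and $q=\lceil\delta^{-2}\rceil$. For a $q$-tuple $z$ of rows, let $Y_z$ be the set of columns whose average over $z$ is positive. For a row $x$, put $\phi_z(x)=\max\{0,H(\{x\},Y_z)\}/b\in[0,1]$. The average of $\phi_z$ over all rows is at most $\|H\|_+$. So, except with probability $(2n)^qe^{-2\delta^2k}\le e^{-n^{1/10}}$, the average of every $\phi_z$ over $R$ is at most $\|H\|_++\delta$. In that case,
\begin{equation}\label{eq:sample}
H(X,Y_z)\le kb(\|H\|_++\delta)\qquad\text{for all }X\subseteq R\text{ and all }z.
\end{equation}

Given a nonempty $X\subseteq R$, choose $z\in X^q$ uniformly. For a column $u$, let $\alpha_u$ and $\beta_u$ be its averages over $X$ and over $z$. Then $\EE|\alpha_u-\beta_u|\le q^{-1/2}\le\delta$, and
\[
\alpha_u{\bf 1}[\beta_u>0]\ge\max\{0,\alpha_u\}-|\alpha_u-\beta_u| .
\]
Summing over $u$ shows that $H(X,Y_z)\ge\max_YH(X,Y)-\delta kb$ for some $z$. Now apply \eqref{eq:sample}.
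\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
A \emph{board of order $n$} is a finite disjoint union of blocks, each a copy of $K_{n,n}$ or $K_{n+1,n+1}$, together with a conflict graph $\Gamma$. The \emph{order} of a block is its number of rows. Two cells on a common line never lie in the same matching, so we assume throughout that such cells do not conflict.

We write $\Gamma(e)$ for the set of cells in conflict with $e$, and $\Gamma(M)=\bigcup_{e\in M}\Gamma(e)$. The \emph{degree}, \emph{line-degree} and \emph{block-degree} of a board are the maximum numbers of cells of a set $\Gamma(e)$ in total, on one line, and in one block, respectively. A \emph{sub-board} is a board which has the same lines and a subset of the cells, with the induced conflict graph. Its conflict-free perfect matchings are also conflict-free perfect matchings of the original board.

Two blocks are \emph{neighbours} if a cell of one conflicts with a cell of the other. If the degree is at most $n$, then a block has at most $n(n+1)^2<n^4$ neighbours. The symmetric LLL therefore gives the following.

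\begin{lem}\label{lem:blockLLL}
Consider a board of large order $n$ and degree at most $n$, with an independent random choice made at each block. Suppose that each block has a bad event of probability at most $n^{-10}$, determined by the choices at that block and its neighbours. Then with positive probability no bad event occurs.
\end{lem}

\subsection{Recursion}
We first reduce to boards with the following property.

\begin{definition}
A board of order $n$ is \emph{sparse} if its degree is at most $(1-n^{-1/200})n$ and its block-degree is at most $n^{1/10}$.
\end{definition}

\begin{lem}\label{lem:halving}
Let $n$ be large and $\ell=\log n$. Suppose that a board of order $n$ has degree at most $D\le n$, line-degree at most $s$ and block-degree at most $b$, where $s\ge1$. Then it has a sub-board of order $\lfloor n/2\rfloor$ whose degree, line-degree and block-degree are at most
\[
\frac D2+4\ell^2\sqrt n,\qquad\frac s2+4\ell^2\sqrt s,\qquad\frac b3+48\ell^4s,
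\]
respectively.
\end{lem}

\begin{proof}
In each block, of order $k$ say, give the sign $\sigma=+1$ to $\lceil k/2\rceil$ uniformly random rows and $\lceil k/2\rceil$ uniformly random columns, making all choices independently. Give the sign $-1$ to the other lines. The cells $xu$ with $\sigma_x=\sigma_u$ form a sub-board of order $\lfloor n/2\rfloor$, in which each old block has become two blocks.

Every sign has mean in $[0,1/n]$. So by Lemma~\ref{lem:subgaussian}, any fixed real weights $w$ on the rows with $\|w\|_1\le n$ satisfy
\begin{equation}\label{eq:signs}
\Bigl|\sum_xw_x\sigma_x\Bigr|\le1+2\ell\|w\|_2
\end{equation}
except with probability $2e^{-\ell^2}$. The same holds for columns.

Fix a cell $e$ and a nonempty set $F\subseteq\Gamma(e)$. Let $d_y\le s$ be the number of cells of $F$ on the line $y$. Applying \eqref{eq:signs} with the weights $d_y$ gives
\begin{equation}\label{eq:linear}
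\Bigl|\sum_{xu\in F}\sigma_x\Bigr|,\ \Bigl|\sum_{xu\in F}\sigma_u\Bigr|\le3\ell\sqrt{s|F|}.
\end{equation}
Next, for each column $u$ meeting $F$, put $w_u=\sum_{x:\,xu\in F}\sigma_x$. By \eqref{eq:signs}, $|w_u|\le3\ell\sqrt{d_u}$ for all these $u$, and so $\|w\|_2\le3\ell\sqrt{|F|}$. Also $\|w\|_1\le|F|\le n$. Conditioning on the row signs and applying \eqref{eq:signs} to the columns, we obtain
\begin{equation}\label{eq:bilinear}
\Bigl|\sum_{xu\in F}\sigma_x\sigma_u\Bigr|\le7\ell^2\sqrt{|F|}.
\end{equation}
In total, \eqref{eq:linear} or \eqref{eq:bilinear} fails with probability $O(ne^{-\ell^2})$.

For each $e$, we require these bounds for $F=\Gamma(e)$ and for its nonempty intersections with single lines and single blocks. There are $O(n^3)$ such sets for the cells $e$ of one block. By Lemma~\ref{lem:blockLLL}, some choice of signs meets all the requirements.

The number of cells of $F$ in the sub-board is $\frac12\sum_{xu\in F}(1+\sigma_x\sigma_u)\le|F|/2+4\ell^2\sqrt{|F|}$. This gives the first two bounds. If $F$ lies in one old block, then the number of its cells in either of the two new blocks is
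\[
\frac14\sum_{xu\in F}(1\pm\sigma_x)(1\pm\sigma_u)\le\frac b4+4\ell^2\sqrt{sb}\le\frac b3+48\ell^4s.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:reduction}
Let $N$ be a large integer and $2N^{-1/200}\le\epsilon<1$. Suppose that a board of order $n_0$ has degree at most $(1-\epsilon)n_0$ and line-degree at most $s_0$, where $1\le s_0\le n_0/(2N)^3$. Then it has a sparse sub-board of order at least $N$.
\end{proposition}

\begin{proof}
Put $n_{j+1}=\lfloor n_j/2\rfloor$ and $\ell_j=\log n_j$, and let $r$ satisfy $N\le n_r<2N$. Starting from $D_0=(1-\epsilon)n_0$, $s_0$ and $b_0=n_0$, apply Lemma~\ref{lem:halving} $r$ times. Let $D_j,s_j,b_j$ be the bounds that it gives after $j$ steps.

As long as $D_j\le n_j$, we have $D_{j+1}/n_{j+1}\le D_j/n_j+n_j^{-1/3}$. These errors sum to at most $5N^{-1/3}\le\epsilon/2$. Hence the lemma applies at every step, and
\[
D_r/n_r\le1-\epsilon/2\le1-n_r^{-1/200}.
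\]

For the other two bounds, note that $n_i<2^{j-i}(n_j+1)$ for $i\le j$. In particular $\ell_i\le\ell_j+j-i+1$ and $2^{-r}n_0<2N$. The latter gives $2^{-r}s_0\le1$ and $2^r\ge(2N)^2$. Since $\sqrt{s_{j+1}}\le\sqrt{s_j/2}+3\ell_j^2$, we have
\[
\sqrt{s_j}\le\sqrt{2^{-j}s_0}+3\sum_{i<j}2^{(i+1-j)/2}\ell_i^2\le2^{(r-j)/2}+O(\ell_j^2).
\]
Also $3^{-r}n_0\le(2/3)^r\cdot2N\le2^{-r/2}\cdot2N\le1$. Therefore
\[
b_r=3^{-r}n_0+48\sum_{j<r}3^{j+1-r}\ell_j^4s_j=O(\ell_r^8),
\]
which is at most $n_r^{1/10}$ for large $N$.
\end{proof}

\subsection{Admissible tilings}\label{sec:tilings}
We now fix a sparse board of large order $n$, and set
\begin{gather*}
\rho=n^{-1/200},\qquad\eta=\rho^2,\qquad s=n^{1/10},\qquad m=n^{1/5},\\
T=\lceil n^{3/10}\rceil,\qquad D=(1+\eta)(1-\rho)n/T .
\end{gather*}
Thus the degree is at most $(1-\rho)n$, the block-degree is at most $s$, and $n/(2T)\le D\le n/T$.

\begin{definition}
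The \emph{test sets} of a block are the sets of all cells on one of its lines, and the rectangles $X\times Y$ in it which have at least $n^{19/10}$ cells. The block is \emph{$p$-dense} in a set $A$ of cells if $|A\cap F|\ge p|F|$ for each of its test sets $F$.
\end{definition}

In this subsection and the next, we analyse one round. The data are a set $A$ of available cells, a number $p\in[\rho/2,1]$, and disjoint families $\mc B$ and $\mc L$ of \emph{current} and \emph{later} blocks. We assume the following.
\begin{enumerate}[(H1)]
\item Every block in $\mc B\cup\mc L$ is $p$-dense in $A$.
\item Every cell conflicts with at most $D$ cells of current blocks.
\end{enumerate}

For a test set $F$ of a later block and a cell $f$ of a current block, define
\[
a_F(f)=|\Gamma(f)\cap A\cap F|,\qquad\mu_F=|A\cap F|D/n .
\]
The bound on the block-degree and (H2) give
\begin{equation}\label{eq:weights}
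a_F(f)\le s,\qquad\sum_fa_F(f)\le n\mu_F .
\end{equation}
By (H1), $\mu_F\ge\rho|F|/(4T)$, so that $\eta^2\mu_F/(6ms)\ge n^{-5/8}|F|/48\ge n^{-2/3}|F|$. Summing over the test sets of one later block, we get
\begin{equation}\label{eq:union}
\sum_F\exp\Bigl(-\frac{\eta^2\mu_F}{6ms}\Bigr)\le(2n+2)e^{-n^{1/3}}+4^{n+1}e^{-n^{6/5}}\le e^{-n^{1/4}}.
\end{equation}

For each current block, write its order as a sum of integers $m_1,\dots,m_h\in[m,2m]$. A \emph{tiling} of the block consists of ordered partitions $X_1,\dots,X_h$ of its rows and $Y_1,\dots,Y_h$ of its columns, with $|X_j|=|Y_j|=m_j$. The rectangles $Q=X_j\times Y_j$ are its \emph{tiles}, and we write $m_Q=m_j$. Put $\omega(f)=1/m_Q$ if the cell $f$ lies in a tile $Q$, and $\omega(f)=0$ if it lies in no tile.

\begin{definition}
A choice of tilings of all the current blocks is \emph{admissible} if the following hold for every tile $Q$ and every test set $F$ of a later block.
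\begin{enumerate}[({A}1)]
\item No two cells of $Q$ conflict.
\item $A\cap Q$ contains $r_Q:=\lceil(1-\eta)p\,m_Q\rceil$ disjoint perfect matchings of $Q$.
\item $Z_Q:=\sum_{f\notin Q}|\Gamma(f)\cap Q|\,\omega(f)\le n^{1/6}$.
\item $W_F:=\sum_fa_F(f)\,\omega(f)\le(1+3\eta)\mu_F$.
\end{enumerate}
\end{definition}

Conditions (A1) and (A2) concern one block at a time, and we will simply condition on them.

\begin{lem}\label{lem:local}
With probability at least $1-\eta$, all tiles in a uniformly random tiling of a current block satisfy (A1) and (A2).
\end{lem}

\begin{proof}
The block contains $O(n^2s)$ conflicting pairs. Each pair involves two rows and two columns, so it lies within a tile with probability at most $(2m/n)^3$. Thus (A1) fails with probability $O(sm^3/n)=O(n^{-3/10})$.

Let $\delta=n^{-1/25}$, and let $H$ be the matrix on the block with entries $p-{\bf 1}_A$. By (H1), $\|H\|_+\le n^{-1/10}\le\delta$. Fix the index of a tile $Q$, write $k=m_Q$, and view $A\cap Q$ as a bipartite graph. Applying Lemma~\ref{lem:sampling} to the rows and then to the columns, we find that
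\begin{equation}\label{eq:tile}
e(X,Y)\ge p|X||Y|-5\delta k^2
\end{equation}
for all sets $X$ of rows and $Y$ of columns of $Q$. By (H1) and Hoeffding's inequality, this graph also has minimum degree at least $(p-\delta)k$. The probability that one of these statements fails for some tile is $O(n^2e^{-n^{1/10}})$.

It remains to deduce (A2) from them. Since $\sqrt\delta=n^{-1/50}$ and $\eta p\ge n^{-3/200}/2$, we have $r_Q\le(p-10\sqrt\delta)k$. To check the condition of Lemma~\ref{lem:flow}, we may assume that $g:=|X|+|Y|-k>0$ and, by symmetry, that $|X|\le|Y|$.

\textbf{Case 1:} $|X|\le\sqrt\delta k$. Then $k-|Y|<\sqrt\delta k$, so each vertex of $X$ has at least $(p-\delta-\sqrt\delta)k\ge r_Q$ neighbours in $Y$. Hence $e(X,Y)\ge r_Q|X|\ge r_Qg$.

\textbf{Case 2:} $|X|>\sqrt\delta k$. As $|Y|\ge k/2$, we have $5\delta k^2\le10\sqrt\delta|X||Y|$. Moreover, $|X||Y|-kg=(k-|X|)(k-|Y|)\ge0$. So \eqref{eq:tile} gives $e(X,Y)\ge(p-10\sqrt\delta)kg\ge r_Qg$.
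\end{proof}

Conditions (A3) and (A4) will follow from the next estimate.

\begin{lem}\label{lem:tiling}
Take a uniformly random tiling of $K_{k,k}$ with any prescribed tile sizes, and let $a(f)\in[0,L]$ be weights on its cells. Then $\sum_fa(f)\omega(f)$ is $(\frac1k\sum_fa(f),L)$-Poissonian.
\end{lem}

\begin{proof}
Fix the partition of the rows. Generate the partition of the columns by a uniformly random bijection $\pi$ from the columns to $k$ slots, of which $m_j$ belong to the $j$th tile. For a column $u$ and a slot $i$ of the $j$th tile, put
\[
g(u,i)=\frac1{m_j}\sum_{x\in X_j}a(xu)\in[0,L].
\]
Our random variable equals $\sum_ug(u,\pi(u))$, and $\sum_{u,i}g(u,i)=\sum_fa(f)$.

Let $h=e^{\theta g}-1$, $h_u=\sum_ih(u,i)$ and $\Sigma=\sum_uh_u$. Then $\Sigma\le\frac{e^{\theta L}-1}L\sum_fa(f)$. Any $t$ given columns go to $t$ given distinct slots with probability $(k-t)!/k!$. Expanding the product and using Maclaurin's inequality, we obtain
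\[
\EE\prod_u\bigl(1+h(u,\pi(u))\bigr)\le\sum_{t=0}^k\frac{(k-t)!}{k!}\sum_{|U|=t}\prod_{u\in U}h_u\le\sum_{t=0}^k\frac{(k-t)!}{k!}\binom kt\Bigl(\frac\Sigma k\Bigr)^t\le e^{\Sigma/k}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:admissible}
There is an admissible choice of tilings.
\end{proposition}

\begin{proof}
Tile the current blocks independently, each uniformly at random conditional on (A1) and (A2). By Lemmas~\ref{lem:local}, \ref{lem:tiling} and \ref{lem:poisson}(b), together with \eqref{eq:weights}, each $W_F$ is $(\mu_F/(1-\eta),s)$-Poissonian. Hence by Lemma~\ref{lem:poisson}(a) and \eqref{eq:union}, the probability that (A4) fails for some test set of a given later block is at most $e^{-n^{1/4}}$.

For (A3), fix a current block $B$ and the index of one of its tiles $Q$. At the cost of a factor $2$ in the probability, we may drop the conditioning in $B$ alone. Reveal the rows and columns of $Q$. The remaining lines of $B$ form a block of order at least $n/2$ which is tiled uniformly, and every $f\in B\setminus Q$ with $\omega(f)>0$ lies in this smaller block.

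The weights $|\Gamma(f)\cap Q|$ are at most $s$. By (H2), their sum over the current blocks is at most $4m^2D$. So, by the same three lemmas, $Z_Q$ is $(8m^2D/n,s)$-Poissonian. As $8m^2D/n\le8n^{1/10}\le n^{1/6}/2$, Lemma~\ref{lem:poisson}(a) with relative deviation $1$ gives
\[
\PP[Z_Q>n^{1/6}]\le\exp(-n^{1/15}/6).
\]
Thus (A3) fails for some tile of $B$ with probability at most $2n\exp(-n^{1/15}/6)$.

Each of these bad events is determined by the tilings of the block in question and its neighbours, so Lemma~\ref{lem:blockLLL} applies.
\end{proof}

\subsection{A single round}
We next match the tiles. This is the step which uses spread.

\begin{proposition}\label{prop:round}
Under (H1) and (H2), there is a conflict-free perfect matching $M\subseteq A$ of the union of the current blocks such that every later block is $p'$-dense in $A\setminus\Gamma(M)$, where
\[
p'=p-\frac{1-\rho/2}T .
\]
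\end{proposition}

\begin{proof}
Fix admissible tilings, and in each tile $Q$ fix $r_Q$ matchings as in (A2). Let $\xi_Q$ be a uniformly random one of them, independently for all $Q$, and let ${\bf P}$ be the resulting product measure. Then $M=\bigcup_Q\xi_Q\subseteq A$ is a perfect matching of the current blocks. The matchings within a tile are disjoint, so
\begin{equation}\label{eq:marginal}
{\bf P}[f\in M]\le\frac{\omega(f)}{(1-\eta)p}.
\end{equation}
We apply Lemma~\ref{lem:spreadLLL} to two families of events. Let $\nu$ be any $\eta$-spread measure.

First, for each conflicting pair $e,f$ of cells which lie in tiles, take the event that $e,f\in M$. By (A1), the two cells lie in different tiles. By \eqref{eq:marginal}, the $\nu$-probability of this event is at most
\[
x_{ef}:=8\rho^{-2}\omega(e)\omega(f).
\]
By (A3), the sum of $x_{ef}$ over the events involving a given tile $Q$ is at most
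\[
8\rho^{-2}Z_Q/m_Q\le8n^{1/100-1/30}\le\eta/4 .
\]

Second, for a test set $F$ of a later block, put $K_F=\sum_{f\in M}a_F(f)$. Each tile contributes at most $2ms$ to this sum. By \eqref{eq:marginal} and (A4), its mean under ${\bf P}$ is at most $(1+3\eta)\mu_F/((1-\eta)p)$. So by Lemma~\ref{lem:poisson}(c), $K_F$ is $((1+6\eta)\mu_F/p,\,2ms)$-Poissonian under $\nu$.

For each later block $B$, take the event that $K_F>(1+8\eta)\mu_F/p$ for some test set $F$ of $B$. By Lemma~\ref{lem:poisson}(a) and \eqref{eq:union}, its $\nu$-probability is at most $x_B:=e^{-n^{1/4}}$. This event is determined by the tiles containing a cell in conflict with a cell of $B$. A given tile is therefore involved in at most $4m^2n$ such events, and $4m^2n\,e^{-n^{1/4}}\le\eta/4$.

By Lemma~\ref{lem:spreadLLL}, some outcome avoids both families. For this outcome $M$ is conflict-free. Since $\eta=\rho^2$, every test set $F$ of a later block satisfies
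\[
|\Gamma(M)\cap A\cap F|\le K_F\le\frac{(1+8\eta)(1+\eta)(1-\rho)}{pT}|A\cap F|\le\frac{1-\rho/2}{pT}|A\cap F| .
\]
As $pT>1$ and $|A\cap F|\ge p|F|$, we conclude that
\[
|(A\setminus\Gamma(M))\cap F|\ge\Bigl(1-\frac{1-\rho/2}{pT}\Bigr)p|F|=p'|F| .\qedhere
\]
\end{proof}

\subsection{Completing the proof}
It remains to distribute the blocks among the rounds.

\begin{proposition}\label{prop:sparse}
Every sparse board of large order has a conflict-free perfect matching.
\end{proposition}

\begin{proof}
We keep the parameters of Section~\ref{sec:tilings}. Give each block an independent uniformly random label in $[T]$. By Lemma~\ref{lem:poisson}(c), the number of conflicts of a given cell in blocks with a given label is $((1-\rho)n/T,s)$-Poissonian. It therefore exceeds $D$ with probability at most $\exp(-\eta^2n/(6Ts))\le e^{-\sqrt n}$. Taking a union bound over the labels and over the cells of one block, and applying Lemma~\ref{lem:blockLLL}, we find a labelling in which each label class satisfies (H2).

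For $0\le t\le T$, put $p_t=1-(1-\rho/2)t/T\ge\rho/2$. Let $A_0$ be the set of all cells, and suppose that the blocks with labels at least $t$ are $p_{t-1}$-dense in $A_{t-1}$. This is true for $t=1$. Apply Proposition~\ref{prop:round} to $A_{t-1}$, with the blocks of label $t$ as current blocks and those of larger label as later blocks. We obtain a matching $M_t\subseteq A_{t-1}$ such that the later blocks are $p_t$-dense in $A_t:=A_{t-1}\setminus\Gamma(M_t)$, so the construction continues.

Each $M_t$ is conflict-free and avoids $\Gamma(M_1\cup\dots\cup M_{t-1})$. Hence $M_1\cup\dots\cup M_T$ is a conflict-free perfect matching of the board.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $C_0\ge2^{200}$ be a large absolute constant, and put $c=(4C_0)^{-3}$ and $N=\lceil C_0\epsilon^{-200}\rceil$. Then $2N^{-1/200}\le\epsilon$ and $s_0:=c\epsilon^{600}n\le n/(2N)^3$. If $s_0<1$, there are no conflicts and any perfect matching will do. Otherwise, Proposition~\ref{prop:reduction} gives a sparse sub-board of order at least $N$. By Proposition~\ref{prop:sparse}, this sub-board has a conflict-free perfect matching.
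\end{proof}

\end{document}
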